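\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\CC{\mathbb{C}}
\def\BB{\mathbb{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\db{\bar\partial}

\begin{document}

\title[Complete K\"ahler manifolds with pseudoconvex boundary]{On complete K\"ahler manifolds with a strongly pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burns showed that a complex hyperbolic manifold of dimension at least three is geometrically finite as soon as its ideal boundary has a compact component. The case of surfaces was left open. We prove that a domain with compact strongly pseudoconvex boundary in a complete K\"ahler manifold has finite volume, and that its boundary is connected and has a Stein filling. This holds in every dimension $n\ge2$, with no assumption on the curvature. It follows that Burns' theorem is true for surfaces, even in variable negative curvature, and that a compact strongly pseudoconvex CR $3$-manifold is embeddable exactly when it bounds a complete K\"ahler surface.
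\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a torsion-free discrete group of automorphisms of the ball $\BB^n$ and let $\Omega$ be its domain of discontinuity in the sphere. Burns discovered that if $n\ge3$ and $\Omega/\Gamma$ has a compact component, then there is no other component and $\Gamma$ is geometrically finite. The published proof is due to Napier and Ramachandran \cite{NR98}. They show more generally that, for $n\geq 3$, a domain with compact strongly pseudoconvex boundary in a complete K\"ahler manifold of Ricci curvature at most $-1$ has finite volume.

Whether Burns' theorem holds for $n=2$ is an open problem, recorded in Kapovich's survey \cite{Ka}. The known proof fills in the boundary by the theorem of Rossi and Andreotti--Siu \cite{Ro,AS}, which is false for surfaces. To our knowledge the best results in dimension two are the following. Ramachandran settled the case where the injectivity radius is bounded below, see \cite{Ka} and \cite{NR95}. Marinescu and Yeganefar \cite{MY} showed that, in pinched negative curvature, finiteness of the volume is equivalent to embeddability of the boundary.

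We solve the problem here, and it turns out that curvature plays no role. In any complete K\"ahler manifold of dimension $n\ge2$, the boundary of a domain with compact strongly pseudoconvex boundary has a Stein filling (Theorem \ref{filling}), and the domain has finite volume (Theorem \ref{volume}). The first statement is of interest mainly for $n=2$. The second removes the curvature hypothesis of \cite{NR98} in all dimensions. Burns' theorem for surfaces is contained in Corollary \ref{burns}.

Our interest in filling ends comes from the work of Chiose and Toma on surfaces of K\"ahler rank one \cite{CT}. They treat an end of an infinite covering as a hole, fill it with a Stein space, and deduce from the finiteness properties of the filling that singular points cannot recur along the end. Their end is hyperconcave, so the filling theorem of Marinescu and Dinh \cite{MD} applies to it. Our hole consists of everything that lies behind the compact boundary, and the quantity which the filling forces to be finite is the volume.

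This hole may have infinitely many ends. It comes neither with the plurisubharmonic function used in \cite{MD} nor with the spectral gap used in \cite{MY}, so a new filling theorem is needed. Its source is Lemma \ref{estimate}. By the K\"ahler identities, the conjugate of an almost harmonic $(0,1)$-form is almost holomorphic. It therefore obeys Hartogs' principle, and this closes the $\db$-Neumann estimate in a collar of the boundary without any information at infinity.

\section{Preliminary facts}

Throughout, $(X,\omega)$ is a K\"ahler manifold of dimension $n\ge2$ and $D\subset X$ is a connected open set. Its boundary $N$ is a non-empty, compact, smooth hypersurface along which $D$ is strongly pseudoconvex. We do not assume that $N$ is connected or that $\bar D$ is compact.

We call $D$ {\it complete} if there are smooth compactly supported functions $\eta_\nu:\bar D\to[0,1]$ such that $\sup|d\eta_\nu|\to0$ and such that, on any given compact set, $\eta_\nu=1$ for large $\nu$. This is the case whenever $(X,\omega)$ is complete. In the rest of this section $D$ is assumed complete.

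Fix a smooth function $\rho\le0$ on $\bar D$, vanishing exactly on $N$, such that $\{\rho\ge-3\}$ is compact and such that $d\rho\ne0$ and $dd^c\rho>0$ on this set. For $-3<t<0$ put
$$D_t=\{\rho<t\},\qquad N_t=\{\rho=t\},\qquad\text{and let}\quad K=\{\rho\ge-2\}.$$
We write $\|\cdot\|$ for the $L^2$ norm on $D$ and $\|\cdot\|_A$ for the $L^2$ norm on a subset $A$. Let $\cH$ be the space of square integrable holomorphic functions on $D$.

\begin{remark}\label{max}
Every $f\in\cH$ satisfies $\sup_{D_t}|f|\le\max_{N_t}|f|$.
\end{remark}

The argument is Yau's \cite{Y}. For $c>\max_{N_t}|f|$, let $v=\max(|f|-c,0)$ on $D_t$ and $v=0$ elsewhere. This function is subharmonic, locally Lipschitz and square integrable. Integration by parts gives
$$\int\eta_\nu^2|dv|^2\le4\int v^2|d\eta_\nu|^2\longrightarrow0.$$
So $v$ is constant, and it vanishes near $N$.

Let $\db$ denote the maximal closed extension of the Cauchy--Riemann operator on $L^2$ forms on $D$, and $\db^*$ its Hilbert space adjoint. For a $(0,1)$-form $a$ in ${\rm Dom}\,\db\cap{\rm Dom}\,\db^*$ set
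$$Q(a)=\|\db a\|^2+\|\db^*a\|^2.$$
Let $\cD$ be the subspace of those forms which are smooth on $\bar D$ and have compact support in $\bar D$. It is dense for the graph norm: multiply by $\eta_\nu$ and then apply the density lemma of \cite[Proposition 2.1.1]{Ho}.

We shall use four classical theorems.

\smallskip
(A) {\it Kohn's estimate} \cite{FK}. For every compact set $K'\subset\bar D$ there is a constant $C$ such that the Sobolev norm of order $1/2$ satisfies $\|a\|_{1/2}^2\le C(Q(a)+\|a\|^2)$ for all $a\in\cD$ supported in $K'$. This estimate is local, so it does not require $\bar D$ to be compact.

\smallskip
(B) {\it Rothstein's extension theorem} \cite{Rot,Siu}. Let $\Delta\subset\CC^m$ be the unit polydisc and $\Delta'$ the closed concentric polydisc of radius $1/2$. An analytic subset of $\Delta\setminus\Delta'$ of pure dimension $n\ge2$ is the restriction of an analytic subset of $\Delta$ of pure dimension $n$.

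\smallskip
(C) {\it Bishop's theorem} \cite{Bi}, \cite[VII.C]{GR}. A reduced Stein space $Z$ of dimension $n$ has a holomorphic map $p:Z\to\CC^n$ such that the preimage of each compact set has compact connected components.

\smallskip
(D) {\it Harvey's extension theorem} \cite{Ha}. A closed positive $(1,1)$-current on the complement of a point in a ball of $\CC^n$, $n\ge2$, extends to a closed positive current on the ball.

\section{The filling}

\begin{thm}\label{filling}
Let $D$ be complete. Then there are a number $t<0$, a connected normal Stein space $Y$, a compact set $Y'\subset Y$ and a holomorphic map $\pi:D\to Y$ which sends $\bar D_t$ into $Y'$ and maps $D\setminus\bar D_t$ biholomorphically onto $Y\setminus Y'$. Moreover $N$ is connected.
\end{thm}

\begin{proof}
We first show that the $\db$-Neumann problem, observed on $K$ only, has a finite-dimensional obstruction. This will produce many functions in $\cH$, from which $Y$ is built.

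\begin{lemma}\label{estimate}
There are $L^2$ forms $e_1,\dots,e_d$ of type $(0,1)$, supported in $K$, and a constant $C$ such that
$$\|a\|_K^2\le C\Big(Q(a)+\sum_{i=1}^d|\langle a,e_i\rangle|^2\Big)$$
for every $(0,1)$-form $a\in{\rm Dom}\,\db\cap{\rm Dom}\,\db^*$.
\end{lemma}

\begin{proof}
By density we may take $a\in\cD$. Let $\theta$ be a smooth function equal to $1$ on $D_{-1}$ and to $0$ near $N$. The form $\theta a$ has compact support in $D$, and $\partial^*(\theta a)=0$ for reasons of type. Since $\omega$ is K\"ahler, the Laplacians of $\partial$ and $\db$ coincide, so $\|\partial(\theta a)\|^2=Q(\theta a)$. As $d\theta$ is supported in $K$, we obtain
\begin{equation}\label{kahler}
\|\partial a\|^2_{D_{-1}}\le C\big(Q(a)+\|a\|_K^2\big).
\end{equation}

Next we estimate $a$ slightly beyond $K$. Let $x\in N_{-2}$. Taking a multiple of the Levi polynomial of $\rho$ as last coordinate, we find holomorphic coordinates $z=(z_1,z')$ centered at $x$ in which
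$$\rho=-2+{\rm Re}\,z_n+\sum\rho_{j\bar k}(x)z_j\bar z_k+o(|z|^2).$$
Because $n\ge2$, we have $\rho>-2$ on a punctured disc in the $z_1$-axis. Hence there are $r,r'>0$ such that
\begin{align*}
\hat U&=\{|z_1|\le2r,\ |z'|\le r'\}\subset D_{-1},\\
A&=\{r\le|z_1|\le2r,\ |z'|\le r'\}\subset K.
\end{align*}
Put $U=\{|z_1|\le r,\ |z'|\le r'\}$.

A smooth function $g$ with compact support in the disc $\{|z_1|<2r\}$ satisfies $\int|g|^2\le C\int|\partial g/\partial z_1|^2$, by integration by parts and the Poincar\'e inequality. Write $a=\sum a_j\,d\bar z_j$. We apply this inequality to $g=\chi(z_1)a_j(z_1,z')$, where $\chi$ is a cut-off function equal to $1$ for $|z_1|\le r$, and we integrate over $z'$. Every derivative $\partial a_j/\partial z_1$ is a coefficient of $\partial a$, so
$$\|a\|_U^2\le C\big(\|\partial a\|_{\hat U}^2+\|a\|_A^2\big).$$
The interiors of finitely many sets $U$ cover $N_{-2}$. The union of these sets with $K$ is a compact neighborhood $K'$ of $K$ in $\bar D$, and \eqref{kahler} gives
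\begin{equation}\label{hartogs}
\|a\|_{K'}^2\le C\big(Q(a)+\|a\|_K^2\big).
\end{equation}

Choose a smooth function $\zeta$ supported in $K'$ and equal to $1$ on $K$. From (A) and \eqref{hartogs} we get
\begin{equation}\label{half}
\|\zeta a\|_{1/2}^2\le C\big(Q(a)+\|a\|_{K'}^2\big)\le C_1\big(Q(a)+\|a\|_K^2\big).
\end{equation}
Let $(e_i)$ be an orthonormal basis of the space of $L^2$ forms of type $(0,1)$ on $K$. By Rellich's lemma, restriction to $K$ is a compact operator from the forms of Sobolev class $1/2$ supported in $K'$ to this space. So for some $d$, independent of $a$,
$$\|a\|_K^2\le\frac1{2C_1}\|\zeta a\|^2_{1/2}+\sum_{i=1}^d|\langle a,e_i\rangle|^2.$$
Inserting \eqref{half} and absorbing $\frac12\|a\|_K^2$ proves the lemma.
\end{proof}

\begin{lemma}\label{approx}
There is a constant $C$ such that for every smooth function $g$ on $\bar D$ supported in $K$ one can find $f\in\cH$ with $\|f-g\|\le C\|\db g\|$.
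\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the $\db$-closed $(0,1)$-forms, and let $a\in{\rm Dom}\,\db^*$. The form $a-\Pi a$ is orthogonal to the range of $\db$, so it lies in $\ker\db^*$. Thus Lemma \ref{estimate} applies to $\Pi a$, and $Q(\Pi a)=\|\db^*a\|^2$. Since $\db g$ is $\db$-closed and supported in $K$,
$$|\langle a,\db g\rangle|=|\langle\Pi a,\db g\rangle|\le C\|\db g\|\Big(\|\db^*a\|^2+\sum|\langle a,\Pi e_i\rangle|^2\Big)^{1/2}.$$
The Hahn--Banach and Riesz theorems, applied in $L^2(D)\oplus\CC^d$, now give $u\in{\rm Dom}\,\db$ and $c\in\CC^d$ with
$$\db g=\db u+\sum c_i\Pi e_i,\qquad\|u\|+|c|\le C\|\db g\|.$$
The sum $\sum c_i\Pi e_i$ lies in the intersection of the range of $\db$ with the span of the $\Pi e_i$. This is a fixed finite-dimensional space, on which $\db$ has a bounded right inverse. So the sum equals $\db u'$ with $\|u'\|\le C\|\db g\|$, and we take $f=g-u-u'$.
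\end{proof}

Denote by $|\cdot|_\infty$ the maximum norm on $\CC^m$.

\begin{lemma}\label{map}
There are $-3<t_1<t_2<0$ and a map $F:D\to\CC^m$ with components in $\cH$ such that $|F|_\infty<1/2$ on $\bar D_{t_1}$, $|F|_\infty>1$ on $N_{t_2}$, and $F$ is an injective immersion on $\{t_1\le\rho\le t_2\}$.
\end{lemma}

\begin{proof}
Let $q\in N$. Take a small coordinate ball $B_q$ centered at $q$, with $B_q\cap\bar D\subset K$. The Levi polynomial gives a holomorphic function $h$ on $B_q$ with $h(q)=0$ and ${\rm Re}\,h\le-c|z|^2$ on $B_q\cap\bar D$, for some $c>0$. Let $\chi:B_q\to[0,1]$ be smooth, compactly supported and equal to $1$ near $q$. Choose $\varepsilon>0$ such that ${\rm Re}\,h\le-2\varepsilon$ at all points of $B_q\cap\bar D$ where $\chi\neq1$.

Put $z_0=1$ and apply Lemma \ref{approx} to $\chi z_je^{kh}$, for $0\le j\le n$ and $k\ge1$. We obtain functions $f_{j,k}\in\cH$. The $L^2$ norm of $f_{j,k}-\chi z_je^{kh}$ and the supremum of its $\db$ are both $O(e^{-2k\varepsilon})$. By the interior estimate for $\db$,
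\begin{equation}\label{peak}
f_{j,k}=\chi z_je^{kh}+O(e^{-2k\varepsilon})
\end{equation}
uniformly on compact subsets of $D$.

On $V_q=\{x\in B_q\cap D:{\rm Re}\,h(x)>-\varepsilon\}$ it follows that $f_{j,k}/f_{0,k}\to z_j$ locally uniformly. So $\cH$ separates the points of $V_q$ and gives local coordinates at each of them. Furthermore $e^{k\varepsilon}|f_{0,k}|$ tends to infinity at each point of $V_q$ and stays bounded at each point of $D\setminus V_q$. Hence $\cH$ separates a point of $V_q$ from every other point of $D$. We fix $t_1$ such that the sets $V_q$ cover $\{t_1\le\rho<0\}$.

For each $q$ choose $0<\varepsilon'\le\varepsilon$ such that ${\rm Re}\,h\le-\varepsilon'$ on $N_{t_1}\cap{\rm supp}\,\chi$. By \eqref{peak} the functions $e^{k\varepsilon'}f_{0,k}$ are uniformly bounded on $N_{t_1}$, hence on $\bar D_{t_1}$ by Remark \ref{max}. They tend to infinity at each point of $V'_q=V_q\cap\{{\rm Re}\,h>-\varepsilon'\}$. We fix $t_2\in(t_1,0)$ such that the sets $V'_q$ cover $N_{t_2}$.

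By compactness, finitely many functions of $\cH$ give the two required inequalities. Finitely many more give an injective immersion of the compact set $\{t_1\le\rho\le t_2\}$. The latter are bounded on $\bar D_{t_1}$, so after multiplying them by a small constant we may add them to the list.
\end{proof}

We now attach a Stein space as in \cite{Ro}. With $\Delta'\subset\Delta\subset\CC^m$ as in (B), set
$$D'=D_{t_2}\cap F^{-1}(\Delta),\qquad O=D\setminus\big(D_{t_2}\cap F^{-1}(\Delta')\big),\qquad W=D'\cap O.$$
The sets $D'$ and $O$ are open and cover $D$. By Lemma \ref{map}, $F$ embeds $W$ properly into $\Delta\setminus\Delta'$. By (B) there is an analytic set $Z\subset\Delta$ of pure dimension $n$ with
$$Z\setminus\Delta'=F(W).$$
No irreducible component of $Z$ is compact, so each of them meets $F(W)$.

Since $D$ is connected, each component of $D'$ has a boundary point in $D$. At such a point $|F|_\infty=1$, so the component meets $W$. By the identity theorem $F(D')\subset Z$. No component of $D'$ is mapped into the singular set of $Z$, so $F|_{D'}$ lifts to the normalization $\tilde Z$.

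Glue $\tilde Z$ and $O$ along $W$. The boundary of $W$ in $\tilde Z$ lies over $\{|w|_\infty=1/2\}$, while its boundary in $O$ lies in $\{|F|_\infty=1\}$. The result is therefore a Hausdorff normal complex space $Y_0$. The lift of $F$ and the identity of $O$ define a holomorphic map $D\to Y_0$. Its image is connected and contains $O$, which meets every component of $Y_0$. Thus $Y_0$ is connected.

The complement of $D\setminus\bar D_{t_2}$ in $Y_0$ contains the image of $\bar D_{t_2}$. It is compact, being the union of the part of $\tilde Z$ over $\{|w|_\infty\le3/4\}$ and of $\bar D_{t_2}\cap\{|F|_\infty\ge3/4\}$. Outside this compact set, $-\log(-\rho)$ is strictly plurisubharmonic and tends to $+\infty$ at infinity. So $Y_0$ is $1$-convex, and it is a proper modification of a normal Stein space $Y$ at finitely many points \cite{Na}. By the maximum principle the exceptional set does not meet $D\setminus\bar D_{t_2}$. The composition $\pi:D\to Y_0\to Y$ has the required properties, with $t=t_2$.

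Finally, let $t_2<s<0$. A desingularization of $Y\setminus\pi(\{\rho>s\})$ is a compact connected complex manifold with strongly pseudoconvex boundary $N_s$. Such a boundary is connected \cite{KR}, and $N_s$ is diffeomorphic to $N$.
\end{proof}

\section{The volume}

\begin{thm}\label{volume}
Let $D$ be complete. Then $\int_D\omega^n<\infty$. Moreover, outside a nowhere dense analytic subset of $D$, the map $\pi$ is an open embedding whose image has full measure in $Y$.
\end{thm}

\begin{proof}
We keep the notation $F$, $D'$, $W$, $Z$ of the previous section. Since $F$ is square integrable, infinite volume could only accumulate over the origin of $\CC^m$. We shall push $\omega$ forward to a closed current away from this point, and then remove the singularity.

Let $|\cdot|$ be the Euclidean norm. Put $\beta=dd^c|F|^2$ and $\omega'=\omega+\beta$.

\begin{lemma}\label{mass}
For all $\varepsilon>0$ and $-3<t<0$, the set $E(\varepsilon,t)=D_t\cap\{|F|>\varepsilon\}$ has finite volume with respect to $\omega'$.
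\end{lemma}

\begin{proof}
We show by induction on $j$ that $\beta^j\wedge\omega^{n-j}$ has finite integral on all these sets. For $j=0$ this holds because $|F|\in L^2(D)$.

Assume the claim for some $j<n$, and let $S=\beta^j\wedge\omega^{n-j-1}$. Choose a smooth convex non-decreasing function $\lambda$ which vanishes on $(-\infty,\varepsilon^2/4]$ and satisfies $\lambda,\lambda'\ge1$ on $[\varepsilon^2,\infty)$. The function $g=\lambda(|F|^2)$ is non-negative and plurisubharmonic. We have $dd^cg^2\ge2\,dg\wedge d^cg$ everywhere, and $dd^cg^2\ge2\beta$ on $\{|F|>\varepsilon\}$.

Fix $t<t'<0$. Let $\eta$ be the product of $\eta_\nu$ with a fixed cut-off function of $\rho$, equal to $1$ on $D_t$ and supported in $D_{t'}$. By Stokes' formula,
$$\int\eta^2dd^cg^2\wedge S=-4\int\eta g\,d\eta\wedge d^cg\wedge S.$$
The Cauchy--Schwarz inequality then gives
$$\int\eta^2dd^cg^2\wedge S\le8\int g^2\,d\eta\wedge d^c\eta\wedge S\le C\int_{E(\varepsilon/2,t')}\omega\wedge S.$$
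Here $C$ does not depend on $\nu$, since $|d\eta|$ is uniformly bounded and $g$ is bounded on $D_{t'}$ by Remark \ref{max}. Letting $\nu\to\infty$ we find $\int_{E(\varepsilon,t)}\beta\wedge S<\infty$.
\end{proof}

Let $\gamma$ be a smooth form with compact support in $\Delta\setminus\{0\}$. The support of $F^*\gamma|_{D'}$ is closed in $\bar D$ and lies in some $E(\varepsilon,t_2)$. The forms $F^*\gamma$ and $\omega$ are bounded with respect to $\omega'$. By Lemma \ref{mass}, the direct images
$$T_k=F_*(\omega^k|_{D'}),\qquad k=0,1,$$
are therefore well defined positive currents on $\Delta\setminus\{0\}$, supported in $Z$. They are closed. Indeed $|d\eta_\nu|_{\omega'}\le|d\eta_\nu|_\omega$, so for $\gamma$ of degree $2n-2k-1$ we have
$$\Big|\int_{D'}\eta_\nu\,\omega^k\wedge F^*d\gamma\Big|=\Big|\int_{D'}d\eta_\nu\wedge\omega^k\wedge F^*\gamma\Big|\le C\sup|d\eta_\nu|\int_{E(\varepsilon,t_2)}\omega'^n,$$
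and the right hand side tends to $0$.

Consider first $T_0$. On $Z_{\rm reg}\setminus\{0\}$ it is given by the function which counts preimages in $D'$. Since $T_0$ is closed, this function is almost everywhere constant on each component. Each component meets $F(W)$, where the function equals $1$. It follows that almost every point of $Y$ has exactly one preimage under $\pi$.

Let $A\subset D$ be the set of points at which $\pi$ is not a local biholomorphism to $Y_{\rm reg}$. It is analytic, and it is nowhere dense because it misses $D\setminus\bar D_{t_2}$. If two points of $D\setminus A$ had the same image, a whole open subset of $Y$ would have two preimages. So $\pi$ embeds $D\setminus A$. The image has full measure, since $\pi(A)$ is a null set by Sard's theorem.

We turn to $T_1$ and the volume. Let $p:Z\to\CC^n$ be given by (C), and extend it holomorphically to $\Delta$. Choose an open ball $B\subset\CC^n$ containing the compact set
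$$L=p(Z\cap\Delta')\cup\{p(0)\}.$$
Let $Z'$ be the union of the finitely many components of $Z\cap p^{-1}(B)$ which meet $Z\cap\Delta'$. They are relatively compact in $Z$, so $p:Z'\to B$ is proper, and hence finite. Define
$$P=p\circ F:\ D'\cap F^{-1}(Z')\longrightarrow B.$$
Then $D_{t_1}\subset P^{-1}(L)$, and $P$ is proper and finite over $B\setminus L$.

The current $T=P_*\omega$ on $B\setminus\{p(0)\}$ is the proper direct image under $p$ of the part of $T_1$ carried by $Z'$. It is therefore a closed positive $(1,1)$-current. By (D) it extends to $B$, so $T=dd^cv$ for a plurisubharmonic function $v$ on $B$. Near a point of $B\setminus L$, a potential of $T$ is obtained by summing bounded local potentials of $\omega$ over the finitely many sheets of $P$. Hence $v$ is locally bounded on $B\setminus L$.

The critical set of $P$ has measure zero, because $F$ is generically an immersion and $p|_{Z'}$ is finite. By the change of variables formula, $T$ is represented on $B\setminus\{p(0)\}$ by the locally integrable form
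$$\tau(y)=\sum_{x\in P^{-1}(y)}(dP_x^{-1})^*\omega_x,$$
which is defined for almost every $y$. The $n$-th power of a sum of positive $(1,1)$-forms dominates the sum of their $n$-th powers. Consequently
\begin{equation}\label{compare}
\int_{D_{t_1}}\omega^n\le\int_{P^{-1}(L)}\omega^n\le\int_L\tau^n.
\end{equation}

Let $v_\delta$ be the standard regularizations of $v$, so that $dd^cv_\delta\to\tau$ almost everywhere. Let $\chi\ge0$ be smooth, compactly supported in $B$ and equal to $1$ near $L$. Fatou's lemma and Stokes' formula give
$$\int_L\tau^n\le\liminf_{\delta\to0}\int\chi\,(dd^cv_\delta)^n=\liminf_{\delta\to0}\int v_\delta\,dd^c\chi\wedge(dd^cv_\delta)^{n-1}.$$
The support of $dd^c\chi$ is a compact subset of $B\setminus L$, and the $v_\delta$ are uniformly bounded near it. By the Chern--Levine--Nirenberg inequality the last integrals are bounded. So $D_{t_1}$ has finite volume by \eqref{compare}. The same is true of $D$, since $\bar D\setminus D_{t_1}$ is compact.
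\end{proof}

\section{Corollaries and remarks}

Let $M=\tilde M/\Gamma$ be a complete Riemannian manifold with universal covering $\tilde M$ and sectional curvature in $[-b^2,-1]$. Let $\Lambda$ be the limit set of $\Gamma$ and $\Omega$ its complement in the sphere at infinity. The convex core $C\subset M$ is the quotient of the closed convex hull of $\Lambda$. Since $\Gamma$ is torsion-free, it is geometrically finite if and only if the unit neighborhood of $C$ has finite volume \cite{Bo}.

\begin{cor}\label{burns}
Let $M=\tilde M/\Gamma$ be a complete K\"ahler manifold of dimension $n\ge2$ with pinched negative sectional curvature. If $\Omega/\Gamma$ has a compact component, then $\Omega/\Gamma$ is connected and $\Gamma$ is geometrically finite. In particular, Burns' theorem holds for all torsion-free discrete subgroups of ${\rm PU}(2,1)$.
\end{cor}

\begin{proof}
If $\Lambda$ has at most one point, then $\Omega$ is connected and $C$ is empty, so there is nothing to prove. Otherwise normalize the curvature as above and let $r$ be the distance to $C$. The geodesic rays which realize this distance identify $M\setminus C$ with $(\Omega/\Gamma)\times(0,\infty)$, the second coordinate being $r$. Let $S$ be a compact component of $\Omega/\Gamma$ and let $E=S\times(0,\infty)$.

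Comparison with the hyperbolic plane shows that $(\sinh r)''\ge\sinh r$ along unit speed geodesics, in the sense of distributions. So $\sinh r$ is strictly convex on $E$. As $M$ is K\"ahler, it is strictly plurisubharmonic there \cite{GW}. By Richberg's theorem \cite{Ri} there is a smooth strictly plurisubharmonic function $\varphi$ on $E$ with $|\varphi-\sinh r|<1$. Take a regular value $c>1+\sinh1$ of $\varphi$. The level set $\{\varphi=c\}$ is compact.

The set $G=(M\setminus E)\cup\{r\le1\}$ is connected and disjoint from $\{\varphi\ge c\}$. Let $D$ be the component of $M\setminus\{\varphi\ge c\}$ containing it. The boundary of $D$ is a non-empty union of components of $\{\varphi=c\}$, so Theorem \ref{volume} applies and $G$ has finite volume. Since $G$ contains the unit neighborhood of $C$, the group $\Gamma$ is geometrically finite.

Suppose that some $\xi\in\Omega$ lies over a component other than $S$. The group $\Gamma$ acts freely and properly discontinuously on $\tilde M\cup\Omega$. Hence the part in $\tilde M$ of a small neighborhood of $\xi$ projects injectively into $M\setminus E\subset G$. This part has infinite volume, which is a contradiction.
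\end{proof}

A compact CR manifold is called embeddable if it admits a CR embedding into some $\CC^m$. For strongly pseudoconvex manifolds this can fail only in real dimension three, where we obtain the following criterion.

\begin{cor}\label{cr}
A compact connected strongly pseudoconvex CR $3$-manifold is embeddable if and only if it is the pseudoconvex boundary of a connected complex surface, not necessarily compact, whose interior carries a complete K\"ahler metric.
\end{cor}

\begin{proof}
Given such a surface, remove a thin closed collar of the boundary and apply Theorem \ref{filling} to what remains. Glue the collar back to $Y$ and resolve the singularities. The given CR manifold is now the strongly pseudoconvex boundary of a compact complex surface, so it is embeddable \cite{Ko}.

Conversely, an embeddable manifold bounds a normal Stein surface with finitely many singular points \cite{HL}. The regular part of this surface carries a complete K\"ahler metric, by the construction of \cite{Gr}.
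\end{proof}

Thus Rossi's non-embeddable spheres \cite{Ro} bound no complete K\"ahler surface, whatever its topology. On the other hand, for a torsion-free discrete group $\Gamma\subset{\rm PU}(2,1)$, every compact component of the spherical CR manifold $\Omega/\Gamma$ is embeddable.

An unbounded domain with compact boundary in a complete manifold contains infinitely many disjoint unit balls. So Theorem \ref{volume} also gives the next statement, which should be compared with the results of \cite{NR95} in bounded geometry.

\begin{cor}
Let $X$ be a complete K\"ahler manifold of dimension at least two whose unit balls have volume bounded below by a positive constant. Then every domain in $X$ with non-empty, compact, strongly pseudoconvex boundary is relatively compact.
\end{cor}

\begin{remark}
Theorem \ref{filling} contains the embeddability theorem for the boundaries of hyperconcave ends, on which the compactification in \cite{MD} rests.
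\end{remark}

To see this, let $\varphi:X\to(-\infty,0)$ be smooth, proper and strictly plurisubharmonic, and let $c$ be a regular value. For the K\"ahler form $-dd^c\log(-\varphi)$, the function $\log(-\varphi)$ has bounded gradient. Hence each component of $\{\varphi<c\}$ is complete in the sense of Section 1.

\begin{remark}
None of the hypotheses on the dimension, the boundary or the metric can be dropped.
\end{remark}

The domain $\{|z|>1\}\subset\CC$ is complete and has infinite area. Its product with an elliptic curve is a complete K\"ahler surface of infinite volume with compact Levi flat boundary. A thin collar on the pseudoconvex side of one of Rossi's spheres has no filling. Yet it carries the incomplete K\"ahler metric $dd^c\rho$, and it also carries complete Hermitian metrics.

We have shown that $D$ occupies almost all of $Y$, but not that it can be compactified. For a hyperconcave end this is known from \cite{MD}. We do not know the answer to the following.

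\begin{question}
Suppose that $D$ is complete, with bounded sectional curvature and with Ricci curvature at most $-1$. Is $D$ biholomorphic to the complement of a compact analytic subset in a proper modification of $Y$?
\end{question}

\end{document}
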